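\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Area and genus of CMC surfaces of finite index\\ under a scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
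\maketitle

\begin{abstract}
Let $X$ be a Riemannian $3$-manifold with scalar curvature $\rho$, and let $M\looparrowright X$ be a complete, connected, two-sided surface of constant mean curvature $H$, genus $g$ and index at most $I\geq 1$. With no assumption on the injectivity radius or the sectional curvature of $X$, we prove the following estimates, stated here for orientable $M$.
\begin{enumerate}
\item If $3H^2+\frac12\rho\geq-\kappa$ with $\kappa\geq 0$, then $\kappa\Area(M)\geq(3-\ve)\pi(g-1)-C(\ve)I$ for every small $\ve>0$. The constant $3\pi$ is optimal.
\item If $3H^2+\frac12\rho\geq0$, then $g\leq 18I+1$. If $\Ric\geq0$, then $g\leq\frac{11}{3}I+1$.
\item If $3H^2+\frac12\rho\geq c>0$, then $M$ is compact and $\Area(M)\leq16\pi I/c$.
\end{enumerate}
These results improve theorems of Meeks and P\'erez and of Caniato. They follow from a new upper bound for the Laplace eigenvalues of a closed surface, which also shows that the supremum of $\lambda_1\cdot\Area$ over metrics of genus $g$ is asymptotic to $\pi g$.
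\end{abstract}

\section{Introduction}

In what follows, $X$ is a Riemannian $3$-manifold with scalar curvature $\rho$, not assumed to be complete unless we say so. An {\it $H$-surface} is a complete, connected surface $M$ without boundary, immersed in $X$ with constant mean curvature $H\geq0$. We write $K$ for its Gaussian curvature, $A_M$ for its second fundamental form and $A^\circ_M$ for the traceless part of $A_M$. Suppose that $M$ is two-sided, as is always the case when $H>0$, and let $N$ be a unit normal. The {\it index} of $M$ is the index of the Jacobi operator
\[
L=\Delta+|A_M|^2+\Ric(N),
\]
that is, the supremum of the dimensions of the subspaces of $C_0^\infty(M)$ on which $-\int fLf$ is negative definite. For one-sided minimal surfaces, functions are replaced by sections of the normal bundle.

As in~\cite{MP}, the genus $g(M)$ of a non-orientable surface means the genus of its oriented cover. We set
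\[
h(M)=g(M)-1\ \text{ if $M$ is orientable},\qquad h(M)=\tfrac12(g(M)-1)\ \text{ otherwise},
\]
so that $h(M)=-\frac12\chi(M)$ when $M$ is closed.

Meeks and P\'erez~\cite[Theorem~1.1]{MP} considered $H$-surfaces of index at most $I$ under the hypotheses
\begin{equation}\label{bg}
X\text{ is complete},\quad \Inj(X)\geq r_0,\quad |\sec_X|\leq K_0,\quad H\leq H_0 .
\end{equation}
With $\lambda=\max\{1,1/r_0,\sqrt{K_0},H_0\}$, they proved that $\lambda^2\Area(M)\geq C_1(I)(g(M)+1)$, and that $C_1(I)$ can be replaced by a universal constant $C<0.02$ once $g(M)\geq G(I)$. They also bounded the area and genus from above when $3H^2+\frac12\rho\geq c>0$. These bounds depend on $I$ through the non-explicit constants of their Hierarchy Structure Theorem~\cite{MPh}.

Our purpose is to remove the hypotheses~\eqref{bg}, to make the dependence on $I$ linear, and to find the best constant relating area and genus. Below, $\kappa\Area(M)$ means $0$ if $\kappa=0$.

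\begin{theorem}[Area and genus estimates]\label{main}
Let $M\looparrowright X$ be a two-sided $H$-surface of index at most $I$, where $I\geq1$. Let $\kappa\geq0$ and $\ve\in(0,\frac14]$, and put $C(\ve)=4\exp(3\pi/\sqrt\ve)$. Then:
\begin{enumerate}
\item\label{i1} If $3H^2+\frac12\rho\geq-\kappa$ along $M$, then
\[
(3-\ve)\pi\,h(M)\leq\kappa\Area(M)+C(\ve)I,\qquad h(M)\leq18I+\frac{\kappa}{4}\Area(M).
\]
\item\label{i2} If $4H^2+\rho-\Ric(N)\geq-\kappa$ along $M$ (for instance, if $\Ric\geq-\kappa/2$), then
\[
(7-\ve)\pi\,h(M)\leq\kappa\Area(M)+C(\ve)I,\qquad h(M)\leq\frac{11}{3}I+\frac{5\kappa}{24\pi}\Area(M).
\]
\item\label{i3} If $3H^2+\frac12\rho\geq0$ along $M$, then $M$ has a finite number $e(M)$ of ends, and
\[
2\pi e(M)+\int_M\left(3H^2+\tfrac12\rho+\tfrac12|A_M^\circ|^2\right)\leq2(4+\sqrt{13})\pi I<16\pi I .
\]
If $3H^2+\frac12\rho\geq c>0$ along $M$, then $M$ is compact, $\Area(M)\leq16\pi I/c$ and $h(M)\leq18I$.
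\item\label{i4} The constants $3\pi$ and $7\pi$ are optimal, even for index one. More precisely, for each $\ve\in(0,\frac14)$ there is a closed manifold $X$ with $\rho\geq-\frac32-3\ve$ everywhere, which admits closed, orientable, two-sided, totally geodesic immersed surfaces $M$ of index one and of every sufficiently large genus, with $\Area(M)=4\pi h(M)$ and $\rho-\Ric(N)=-\frac74-\ve$ along $M$.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} is false for one-sided surfaces (Remark~\ref{onesided}). Under~\eqref{bg} we can treat these by a separate argument, and we obtain the following form of items~1 and~2 of~\cite[Theorem~1.1]{MP}.

\begin{theorem}[Estimates in bounded geometry]\label{main2}
Assume~\eqref{bg}, and let $M\looparrowright X$ be an $H$-surface of index at most $I\geq0$. Then:
\begin{enumerate}
\item There is a universal constant $C_0>0$ such that, whether $M$ is one-sided or two-sided,
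\[
\Area(M)\geq\frac{C_0}{(I+1)\lambda^2}\,(g(M)+1).
\]
For two-sided $M$ one can take $C_0=1/23$.
\item If $M$ is two-sided and $g(M)\geq16I+4$, then $\Area(M)\geq(g(M)+1)/\lambda^2$.
\end{enumerate}
In both items, the order of the dependence on $I$ is optimal.
\end{theorem}

Chodosh, Ketover and Maximo~\cite{CKM} bounded the area and genus of embedded minimal surfaces of bounded index in a closed $3$-manifold of positive scalar curvature. For embedded minimal surfaces in any closed $3$-manifold, Song~\cite{So} proved $g\leq C(X)(I+1)\Area$ and conjectured $g\leq C(X)(I+\Area)$.

The work closest to ours is that of Caniato~\cite{Ca}, who proved Song's conjecture. For closed, orientable, two-sided minimal immersions he also showed that
\[
g\leq1+8I+\frac{7K_0}{4\pi}\Area\qquad\text{if }\sec_X\geq-K_0,
\]
and that $g\leq 1+8I$ if $\Ric\geq0$. When $X$ is closed and $\rho>0$, he bounded genus, area and total curvature by $C(X)(I+1)$, with a constant depending on the metric of $X$. Items~\ref{i1} and~\ref{i3} of Theorem~\ref{main} make the constants in this last result universal, and they allow $\rho$ to vanish or, in item~\ref{i1}, to be negative. Item~\ref{i2} replaces $8$ by $\frac{11}3$ and $\frac7{4\pi}$ by $\frac5{6\pi}$, using only a Ricci bound. Caniato asked for the best constant $C_*$ in the inequality $g\leq C_*I$ when $\Ric>0$, and noted that $3\leq C_*\leq8$. Since $\lfloor1+\frac{11}{3}I\rfloor\leq4I$, we obtain $C_*\leq4$. Our estimates also cover $H>0$, and surfaces that are non-orientable or non-compact.

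Caniato's proof bounds the integral of a potential of given index by $4\pi g$ plus further terms. Under a scalar curvature hypothesis, this $4\pi g$ cancels exactly against the Gauss--Bonnet term. The Eigenvalue Theorem of Section~\ref{sec:eig} lowers the coefficient $4\pi$ to $\pi+\ve$, which is best possible.

We do not determine the best coefficients of $I$ in Theorem~\ref{main}, nor the best ratio of area to genus under a bound on $|\sec_X|$. We have not been able to extend item~2 of Theorem~\ref{main2} to immersed one-sided surfaces.

\section{The Eigenvalue Theorem}\label{sec:eig}

In this section $\Sigma$ is a closed connected Riemannian surface, orientable or not, with $h=h(\Sigma)$ and Laplace eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$.

\begin{definition}
A {\it profile} is a non-increasing Lipschitz function $a\colon[0,1]\to[0,\infty)$ with $a(0)>a(1)=0$. We extend it by zero to $[1,\infty)$, and we define
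\[
D(a)=\int_0^1a^2-\Big(\int_0^1a\Big)^2>0,\qquad
\alpha(a)=\frac{4\pi}{D(a)}\int_0^1t\,a'(t)^2dt,\qquad
\beta(a)=\frac{4\pi}{D(a)}\int_0^1t^2a'(t)^2dt .
\]
\end{definition}

\begin{theorem}[Eigenvalue Theorem]\label{eig}
For every profile $a$ and every $k\geq1$,
\begin{equation}\label{eq:eig}
\lambda_k\Area(\Sigma)\leq\alpha(a)\,k+\beta(a)\,h .
\end{equation}
In particular, $\lambda_k\Area(\Sigma)\leq(1+\ve)\pi\left[h+k\exp(3\pi/\sqrt\ve)\right]$ for all $\ve\in(0,\frac14]$.
\end{theorem}

Let $\Lambda_k(g)$ be the supremum of $\lambda_k\Area$ over closed orientable surfaces of genus $g$. Theorem~\ref{eig} and the existence of hyperbolic surfaces with $\lambda_1\to\frac14$ (see~\cite{HM} and Section~\ref{sec:ex}) give
\[
\lim_{g\to\infty}\Lambda_k(g)/g=\pi\qquad\text{whenever }1\leq k=o(g).
\]
For $k=1$, the upper limit was bounded by $4\pi$ through the Yang--Yau inequality~\cite{YY}, by about $3.42\pi$ by Karpukhin and Vinokurov~\cite{KV}, and by $4(3-\sqrt5)\pi\approx3.06\pi$ by Ros~\cite{Ros}. Bounds for all $k$ are due to Korevaar~\cite{Ko} and, in additive form, to Hassannezhad~\cite{Has}.

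Bourguignon, Li and Yau~\cite{BLY} used a balanced holomorphic curve in projective space as a test map, and Ros~\cite{Ros} added a term involving its tangent lines. We use the whole osculating flag. The passage from balancing to higher eigenvalues in Section~\ref{sec:pf} follows Caniato~\cite{Ca}, who carried it out for rank one projections; it is related to Kr\"oger's averaging argument~\cite{Kr}.

\subsection{The energy of the osculating flag}

Let $\wh\Sigma=\Sigma$ and $s=1$ if $\Sigma$ is orientable. Otherwise let $\wh\Sigma\to\Sigma$ be the oriented cover and $s=2$. Then $\wh\Sigma$ is a Riemann surface of genus $\gamma=sh+1$. Fix $n\geq\gamma+2$ and a holomorphic line bundle $\mathcal L$ on $\wh\Sigma$ of degree $n+\gamma-1$. By Riemann--Roch, $\mathcal L$ has no base points and its space of sections has dimension $n$. A basis of sections is given locally by a holomorphic map $f$ into $\C^n$ with linearly independent components.

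For $1\leq m\leq n$, the Wronskian $f_m=f\wedge f'\wedge\dots\wedge f^{(m-1)}$ is not identically zero. It is a section of $\mathcal L^m\otimes\mathcal K^{m(m-1)/2}\otimes\bigwedge^m\C^n$, where $\mathcal K$ is the canonical bundle. After dividing out its zeros, it defines a holomorphic family of $m$-planes $F_m(y)\subset\C^n$, $y\in\wh\Sigma$, with $F_m\subset F_{m+1}$. The degree $d_m$ of this family satisfies
\begin{equation}\label{deg}
0\leq d_m\leq m(n+\gamma-1)+m(m-1)(\gamma-1)=m(n+msh).
\end{equation}
Let $\Pi_m$ be the orthogonal projection onto $F_m$. Given $a_1\geq\dots\geq a_n=0$ with $a_1>0$, define
\[
P=\sum_{m=1}^{n-1}(a_m-a_{m+1})\Pi_m .
\]
This is a smooth map from $\wh\Sigma$ to the Hermitian matrices with eigenvalues $a_1,\dots,a_n$. On Hermitian matrices we use the inner product $\langle Y,Z\rangle=\tr(YZ)$.

\begin{lemma}\label{energy}
$\displaystyle\int_{\wh\Sigma}|\nabla P|^2\leq4\pi\sum_{m=1}^{n-1}(a_m-a_{m+1})^2\,m(n+msh)$.
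\end{lemma}

\begin{proof}
Work in a holomorphic coordinate $z=x_1+ix_2$, away from the zeros of the Wronskians. Let $v_1,\dots,v_n$ be the Gram--Schmidt orthonormalization of $f,f',\dots,f^{(n-1)}$. Then $\partial_zv_m\in F_{m+1}$ and $\partial_{\bar z}v_m\in F_m$. Hence the $v_{m+1}$-component of $dv_m$ has the form $p_m\,dz$, and
\[
d\Pi_m=p_m\,dz\;v_{m+1}v_m^*+\ov{p_m}\,d\bar z\;v_mv_{m+1}^* .
\]
In particular, the $d\Pi_m$ are pointwise orthogonal to each other. The component of $d(v_1\wedge\dots\wedge v_m)$ orthogonal to $v_1\wedge\dots\wedge v_m$ is $p_m\,dz\;v_1\wedge\dots\wedge v_{m-1}\wedge v_{m+1}$, so $|p_m|^2=\partial_z\partial_{\bar z}\log|f_m|^2$. Therefore
\[
\int_{\wh\Sigma}|\nabla\Pi_m|^2=4\int_{\wh\Sigma}|p_m|^2dx_1dx_2=4\pi d_m,
\]
and the lemma follows from~\eqref{deg}.
\end{proof}

\subsection{A test map on $\Sigma$}

For $x\in\Sigma$, let $P_1(x),\dots,P_s(x)$ be the values of $P$ at the points above $x$, and put
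\[
B(x)=\Big(\sum_{i=1}^sP_i(x)^2\Big)^{1/2}.
\]
In the orientable case $B=P$, and the next lemma is trivial.

\begin{lemma}\label{descend}
The map $B$ is Lipschitz, and
\[
|B|^2=s\sum_ma_m^2,\qquad\tr B\leq s\sum_ma_m,\qquad\int_\Sigma|\nabla B|^2\leq\int_{\wh\Sigma}|\nabla P|^2 .
\]
\end{lemma}

\begin{proof}
The first identity is clear. For $\eta>0$, let $S=(\eta\Id+\sum P_i^2)^{1/2}$. This map is smooth and tends uniformly to $B$ as $\eta\to0$. The matrices $U_i=P_iS^{-1}$ satisfy $\sum U_i^*U_i\leq\Id$. Thus $\tr(B^2S^{-1})=\sum\tr(P_iU_i)\leq\sum\tr P_i$, and letting $\eta\to0$ gives the bound for $\tr B$.

The operator $Y\mapsto\sum U_i^*YU_i$ on Hermitian matrices does not increase the operator norm, so its eigenvalues are at most $1$. It is self-adjoint for the inner product $\tr(SYSZ)$. Hence $\sum\tr(P_iYP_iY)\leq\tr(SYSY)$, which is a case of Wigner--Yanase concavity~\cite{WY}. Together with $\sum P_i^2\leq S^2$, this gives
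\[
\sum_i|P_iY+YP_i|^2\leq|SY+YS|^2 .
\]
Let a dot denote a directional derivative, and choose $Y$ with $SY+YS=\dot S$. Differentiating $S^2$, we find
\[
|\dot S|^2=\langle S\dot S+\dot SS,Y\rangle=\sum_i\langle\dot P_i,P_iY+YP_i\rangle\leq\Big(\sum_i|\dot P_i|^2\Big)^{1/2}|\dot S| .
\]
So $|\nabla S|^2\leq\sum|\nabla P_i|^2$ for every $\eta$, and the remaining assertions follow.
\end{proof}

\subsection{Balancing}

Let $\mu$ be the area measure of $\Sigma$, normalized to have mass one.

\begin{lemma}\label{balance}
The basis of sections of $\mathcal L$ can be chosen so that $\int_\Sigma B\,d\mu$ is a multiple of $\Id$.
\end{lemma}

\begin{proof}
For a traceless Hermitian matrix $Y$, let $P_Y$ and $B_Y$ be the maps built from $e^Yf$, whose osculating spaces are $e^YF_m$. Let $\Phi(Y)$ be the traceless part of $\int B_Y\,d\mu$. The map $\Phi$ is continuous; suppose that it has no zero. Brouwer's theorem, applied to $Y\mapsto-j\Phi(Y)/|\Phi(Y)|$ on the ball of radius $j$, gives $Y_j$ such that $|Y_j|=j$ and $\Phi(Y_j)$ is a negative multiple of $Y_j$.

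After passing to a subsequence, there is $w\in\{1,\dots,n-1\}$ such that the gap between the $w$-th and the $(w+1)$-th largest eigenvalues of $Y_j$ tends to infinity. We may also assume that the span $W_j$ of the top $w$ eigenvectors converges to a subspace $W$. Let $E_j$ and $E$ be the orthogonal projections onto $W_j$ and $W$. Since $\tr(E_jY_j)\geq0$,
\begin{equation}\label{fatou}
0\geq\tr(E_j\Phi(Y_j))=\int_\Sigma\Big[\tr(E_jB_{Y_j})-\frac wn\tr B_{Y_j}\Big]d\mu .
\end{equation}

The $w$ components of $Ef$ are linearly independent, so their Wronskian has finitely many zeros. Thus $F_w(y)\cap W^\perp=\{0\}$ for all but finitely many $y\in\wh\Sigma$. For such $y$ and large $j$, the space $F_w(y)$ is the graph of a linear map $T_j\colon W_j\to W_j^\perp$ of bounded norm. Then $e^{Y_j}F_w(y)$ is the graph of $e^{Y_j}T_je^{-Y_j}$, whose norm tends to zero, and so $e^{Y_j}F_w(y)\to W$. Consequently every subsequential limit of $P_{Y_j}(y)$ preserves $W$, and has eigenvalues $a_1,\dots,a_w$ on $W$ and $a_{w+1},\dots,a_n$ on $W^\perp$.

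It follows that, for all but finitely many $x$, every subsequential limit $B_\infty$ of $B_{Y_j}(x)$ preserves $W$, is at least $\sqrt s\,a_w$ on $W$, and is at most $\sqrt s\,a_{w+1}$ on $W^\perp$. Moreover $B_\infty$ is not scalar: since $a_1>a_n$, the mean eigenvalue of $B_\infty^2$ is larger on $W$ than on $W^\perp$. Hence $\tr(EB_\infty)>\frac wn\tr B_\infty$. The integrands in~\eqref{fatou} are therefore uniformly bounded and have positive lower limit almost everywhere. This contradicts Fatou's lemma.
\end{proof}

\subsection{Proof of inequality~\eqref{eq:eig}}\label{sec:pf}

Choose the basis as in Lemma~\ref{balance}, and let $\sigma=s\sum a_m$. Then $\int B\,d\mu\leq\frac\sigma n\Id$ by Lemma~\ref{descend}. Since $B\geq0$, the Cauchy--Schwarz inequality gives, for every Hermitian $Y$,
\[
\int_\Sigma\langle B,Y\rangle^2d\mu\leq\int_\Sigma\tr(B)\tr(BY^2)\,d\mu\leq\frac{\sigma^2}{n}|Y|^2 .
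\]
Let $\phi_0,\phi_1,\dots$ be an orthonormal basis of $L^2(\mu)$ of real eigenfunctions, and let $B_j=\int\phi_jB\,d\mu$. The last inequality implies that $|B_j|^2\leq\sigma^2/n$ for each $j$. Hence
\[
\int_\Sigma|\nabla B|^2=\Area(\Sigma)\sum_j\lambda_j|B_j|^2\geq\lambda_k\Area(\Sigma)\Big(\int_\Sigma|B|^2d\mu-\frac{k\sigma^2}{n}\Big).
\]

Now put $\tau=sk/n$, $t_m=m\tau$ and $a_m=a(t_m)$. Then $a_n=0$, and $a_1>0$ for large $n$. We have
\[
m(n+msh)=\frac{s}{\tau^{2}}(kt_m+ht_m^2),\qquad(a_m-a_{m+1})^2\leq\tau\int_{t_m}^{t_{m+1}}(a')^2 .
\]
Applying Lemmas~\ref{energy} and~\ref{descend} and multiplying by $\tau/s$, we obtain
\[
\lambda_k\Area(\Sigma)\Big[\tau\sum_ma_m^2-\Big(\tau\sum_ma_m\Big)^2\Big]\leq4\pi\sum_{m=1}^{n-1}(kt_m+ht_m^2)\int_{t_m}^{t_{m+1}}(a')^2 .
\]
As $n\to\infty$, the bracket tends to $D(a)$ and the right-hand side tends to $4\pi\int_0^1(kt+ht^2)(a')^2$. This proves~\eqref{eq:eig}.

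\subsection{Two families of profiles}

For $a=(1-t)^\nu$ with $\nu\geq1$, direct integration gives
\begin{equation}\label{power}
\beta(a)=4\pi\frac{(\nu+1)^2}{\nu(2\nu-1)},\qquad\alpha(a)=\Big(\nu+\frac12\Big)\beta(a).
\end{equation}
For $k=1$, the choices $\nu=1$ and $\nu=2$ recover the sharp bounds $8\pi$ for the sphere~\cite{He} and $12\pi$ for the projective plane~\cite{LY}. The next lemma completes the proof of Theorem~\ref{eig}.

\begin{lemma}\label{hardy}
For each $\ve\in(0,\frac14]$ there is a profile $a$ such that, for all $k\geq1$ and $h\geq-1$,
\[
\alpha(a)k+\beta(a)h\leq(1+\ve)\pi\left[h+k\exp(3\pi/\sqrt\ve)\right].
\]
\end{lemma}

\begin{proof}
Let $\omega=\sqrt\ve/3\leq\frac16$ and $y=\log(1/t)$. The first positive critical point $y_0$ of $e^{y/2}\sin\omega y$ lies in $(\frac\pi{2\omega},\frac\pi\omega)$. Define $a=e^{y/2}\sin\omega y$ for $y\leq y_0$, and let $a$ be constant for $y\geq y_0$. On $[e^{-y_0},1]$ we have $(t^2a')'=-(\frac14+\omega^2)a$. Integration by parts gives
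\[
\int_0^1t^2(a')^2\leq\Big(\frac14+\omega^2\Big)\int_0^1a^2 .
\]
Furthermore,
\[
\int_0^1a^2\geq\int_0^{\pi/2\omega}\sin^2\omega y\,dy=\frac{\pi}{4\omega},\qquad\int_0^1a\leq\int_0^\infty\omega ye^{-y/2}dy=4\omega .
\]
Thus $D(a)\geq(1-64\omega^3/\pi)\int a^2\geq(1-3.4\,\omega^2)\int a^2$, and
\[
\beta(a)\leq\pi\frac{1+4\omega^2}{1-3.4\,\omega^2}\leq\pi(1+9\omega^2)=\pi(1+\ve).
\]
Since $a'=0$ for $t<e^{-\pi/\omega}$, we also have $\alpha(a)\leq e^{\pi/\omega}\beta(a)$. The lemma follows because $h+ke^{\pi/\omega}>0$.
\end{proof}

\section{The proof of Theorem~\ref{main}}

We first extend Theorem~\ref{eig} to operators $\Delta+V$ with $V$ smooth, and then to complete surfaces. We write $Q_V(f)=\int(|\nabla f|^2-Vf^2)$. In Sections~\ref{sec:sign} and~\ref{sec:complete} we fix a profile $a$ and abbreviate $\alpha=\alpha(a)$, $\beta=\beta(a)$.

\subsection{Potentials that change sign}\label{sec:sign}

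Grigor'yan, Nadirashvili and Sire~\cite{GNS} observed that lower bounds for the index can be reduced to the case of non-negative potentials. We give a short argument that preserves the constants.

\begin{proposition}\label{signed}
Let $(\Sigma,ds^2)$ be closed and connected, and suppose that $\Delta+V$ has index at most $I$, where $I\geq1$. Then $\int_\Sigma V\leq\alpha I+\beta h(\Sigma)$.
\end{proposition}

\begin{proof}
The right-hand side is positive by Theorem~\ref{eig}, so we may assume that the mean value $\ov V$ of $V$ is positive. For $p>2$, minimize $Q_V(u)$ subject to $\int|u|^p=\Area(\Sigma)$. The embedding $H^1\subset L^p$ is compact, so there is a minimizer $u\geq0$. It is smooth and positive by elliptic regularity and the maximum principle, and it satisfies
\[
\Delta u+Vu=\theta u^{p-1},\qquad\theta\Area(\Sigma)=-Q_V(u)\geq-Q_V(1)=\int_\Sigma V .
\]
Let $u_*=\max u$. Evaluating the equation at a maximum point gives $u_*^{p-2}\leq\max V/\ov V$, so $\limsup_{p\to\infty}u_*\leq1$. For every $f$,
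\[
Q_V(uf)=\int_\Sigma\left(u^2|\nabla f|^2-\theta u^pf^2\right)\leq u_*^2\int_\Sigma|\nabla f|^2-\int_\Sigma\theta u^pf^2 .
\]
Hence the metric $\theta u^pds^2$ has $\lambda_I\geq u_*^{-2}$, for otherwise $Q_V$ would be negative definite on a space of dimension $I+1$. The area of this metric is $\theta\Area(\Sigma)\geq\int V$. Theorem~\ref{eig} now gives $\int V\leq u_*^2(\alpha I+\beta h(\Sigma))$, and we let $p\to\infty$.
\end{proof}

\subsection{Complete surfaces}\label{sec:complete}

\begin{proposition}\label{complete}
Let $(M,ds^2)$ be a complete connected surface on which $\Delta+V$ has index at most $I$, where $I\geq1$. Let $b\geq1$, and suppose that the negative part $q_-$ of $q=V+bK$ is integrable. Then $M$ is conformally a closed surface with a finite number $e(M)\geq0$ of punctures, and
\begin{equation}\label{key}
\int_Mq+2\pi b\,e(M)+4\pi b\,h(M)\leq\alpha I+\beta h(M).
\end{equation}
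If moreover $b=1$ and $q\geq c>0$, then $M$ is compact.
\end{proposition}

\begin{proof}
For compact $M$ this is Proposition~\ref{signed} together with the Gauss--Bonnet formula. Assume that $M$ is not compact. We adapt the conformal change of metric of Fischer-Colbrie~\cite{FC}. By~\cite[Proposition~1]{FC}, finiteness of the index gives a smooth function $u>0$ on $M$ with $\Delta u+Vu=0$ outside a compact set. Put $v=\frac1b\log u$.

Choose a smooth integrable function $q_0\geq q_-$, with $q_0=0$ if $q\geq0$. Let $\mathbb D\subset M$ be a small closed disk, and let $G$ be the minimal Dirichlet Green function of $M\setminus\mathbb D$. Since $G(x,\cdot)$ is bounded away from its pole, $f=\int G(\cdot,y)q_0(y)\,dy$ is finite and non-negative, and $\Delta f=-q_0$ outside $\mathbb D$. Extend $f$ smoothly over $\mathbb D$, by zero if $q_0=0$. The flux of each $G(\cdot,y)$ across $\partial\mathbb D$ is at most $1$, and so
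\begin{equation}\label{flux}
\int_M\Delta f\leq0 .
\end{equation}
Outside a compact set $\mathcal C$, the curvature of $d\wt s^2=e^{2(v+f)}ds^2$ satisfies
\begin{equation}\label{curv}
\wt K\,d\wt A=(K-\Delta v-\Delta f)\,dA=\Big(\frac qb+q_0+b|\nabla v|^2\Big)dA\geq|\wt\nabla v|^2d\wt A .
\end{equation}

Consider a minimizing unit speed geodesic of $d\wt s^2$ in $M\setminus\mathcal C$, with parameter $t\in[t_1/2,2t_2]$, and let $T=\log(t_2/t_1)>0$. The second variation of length gives $\int\wt K\varphi^2\leq\int(\varphi')^2$ whenever $\varphi$ vanishes at the endpoints. Take $\varphi=\sqrt t$ on $[t_1,t_2]$, and $\varphi$ affine on the two remaining intervals. Using~\eqref{curv} and then Cauchy--Schwarz, we get
\begin{equation}\label{ray}
\int_{t_1}^{t_2}t\,v'(t)^2dt\leq\int_{t_1}^{t_2}t\wt K\,dt\leq\frac T4+3,\qquad|v(t_2)-v(t_1)|\leq\frac T2+3 .
\end{equation}

\begin{claim}
The metric $d\wt s^2$ is complete.
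\end{claim}

\begin{proof}[Proof of the claim]
Otherwise there is a minimizing unit speed geodesic in $M\setminus\mathcal C$, with parameter $t\in(0,\ell]$, that diverges in $M$ as $t\to0$. By~\eqref{ray}, $e^{-v(t)}\leq Ct^{-1/2}$. So this divergent curve has finite length $\int_0^\ell e^{-v}dt$ in the metric $e^{2f}ds^2$. That metric is complete because $f$ is bounded from below, which is a contradiction.
\end{proof}

If $b=1$ and $q\geq c>0$, then $f=0$ and $\wt K\geq ce^{-2v}$ outside $\mathcal C$. Along a geodesic ray of $d\wt s^2$, the second inequality in~\eqref{ray} gives $t\wt K\geq c'>0$ for large $t$. This contradicts the first inequality in~\eqref{ray}, and proves the last sentence of the proposition.

In general, $d\wt s^2$ is complete and $\wt K\geq0$ outside $\mathcal C$. By the theorems of Huber and Cohn-Vossen~\cite{Hu}, $M$ is conformally a closed surface $\ov M$ with $e(M)$ punctures, and $\int\wt K\,d\wt A\leq2\pi\chi(M)$. By~\eqref{curv}, $q$ and $|\nabla v|^2$ are integrable.

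Logarithmic cutoffs at the punctures provide smooth, compactly supported functions $\theta_j\colon M\to[0,\frac\pi2]$ that equal $\frac\pi2$ on an exhaustion of $M$ and satisfy $\int|\nabla\theta_j|^2\to0$. Let $\eta_j=\sin\theta_j$. Then $\int\eta_j^2\Delta v=-2\int\eta_j\langle\nabla\eta_j,\nabla v\rangle\to0$, so~\eqref{flux} and~\eqref{curv} give
\begin{equation}\label{GB}
\lim_{j\to\infty}\int_M\eta_j^2K=\int_M\wt K\,d\wt A+\int_M\Delta f\leq2\pi\chi(M)=-4\pi h(M)-2\pi e(M).
\end{equation}
Let $V_j=\eta_j^2V-|\nabla\theta_j|^2$, which has compact support. For $\phi\in C^\infty(\ov M)$,
\[
Q_{V_j}(\phi)=Q_V(\phi\sin\theta_j)+\int_M|\nabla(\phi\cos\theta_j)|^2 .
\]
Hence $Q_{V_j}$ has index at most $I$ on $C^\infty(\ov M)$. By conformal invariance of the Dirichlet integral, Proposition~\ref{signed} applies on $\ov M$ and yields
\[
\int_M\eta_j^2q-b\int_M\eta_j^2K-\int_M|\nabla\theta_j|^2\leq\alpha I+\beta h(M).
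\]
Letting $j\to\infty$ and using~\eqref{GB}, we obtain~\eqref{key}.
\end{proof}

\subsection{Proof of items~\ref{i1}, \ref{i2} and~\ref{i3} of Theorem~\ref{main}}

Let $V=|A_M|^2+\Ric(N)$. The Gauss equation gives
\begin{equation}\label{gauss}
V+K=3H^2+\tfrac12\rho+\tfrac12|A_M^\circ|^2,\qquad V+2K=4H^2+\rho-\Ric(N).
\end{equation}
Take $b=1$ for item~\ref{i1} and $b=2$ for item~\ref{i2}, so that $q=V+bK\geq-\kappa$. We may assume that $\kappa\Area(M)<\infty$. Then $q_-$ is integrable, and~\eqref{key} shows that for every profile $a$,
\[
4\pi b\,h(M)\leq\kappa\Area(M)+\alpha(a)I+\beta(a)h(M).
\]
The profile of Lemma~\ref{hardy} gives the first inequality in each item, since $(1+\ve)\pi<4$. Formula~\eqref{power}, with $\nu=8$ for $b=1$ and with $\nu=5$ for $b=2$, gives respectively
\[
\frac{13\pi}{10}h(M)\leq\kappa\Area(M)+\frac{459\pi}{20}I,\qquad\frac{24\pi}{5}h(M)\leq\kappa\Area(M)+\frac{88\pi}{5}I .
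\]
These imply the second inequality in each item.

For item~\ref{i3}, take $b=1$ and $\nu=\frac12(3+\sqrt{13})$. Then $\beta=4\pi$ and $\alpha=2(4+\sqrt{13})\pi$. The terms with $h(M)$ cancel in~\eqref{key}, which leaves the stated integral estimate. When $3H^2+\frac12\rho\geq c>0$, compactness follows from Proposition~\ref{complete}, the area bound from the integral estimate, and the genus bound from item~\ref{i1}.

\subsection{Proof of item~\ref{i4} of Theorem~\ref{main}}\label{sec:ex}

We realize a hyperbolic surface of genus two as a totally geodesic surface with Jacobi operator $\Delta+\frac14-\ve$, and then pass to covers.

Let $\mathcal H$ be the regular right-angled hyperbolic hexagon. Its circumradius $R$ satisfies $\cosh R=\sqrt3$, so $R<\pi/2$. Let $\Sigma'$ be the pair of pants obtained by doubling $\mathcal H$ along three alternate sides, and let $\Sigma$ be the double of $\Sigma'$.

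\begin{claim}\label{gap}
Both $\lambda_1(\Sigma)$ and the first Dirichlet eigenvalue of $\Sigma'$ are greater than $\frac14$.
\end{claim}

\begin{proof}
Every point of $\mathcal H$ is within distance $R$ of a vertex, so the distance $r$ to $\partial\Sigma'$ is at most $R$ on $\Sigma'$. Along the geodesics normal to $\partial\Sigma'$, the area density is $\cosh r\in[1,\sqrt3]$. Integrating along them up to the cut locus shows that the first Dirichlet eigenvalue is at least $(\pi/2R)^2/\sqrt3>\frac14$.

Decompose the eigenfunctions of $\Sigma$ according to their parity under the two commuting reflections. An eigenfunction that is odd under one of them vanishes on three alternate sides of $\mathcal H$, and the previous bound applies to it. The others are Neumann eigenfunctions of $\mathcal H$. In the Klein model, $\mathcal H$ is a convex polygon of Euclidean diameter at most $\sqrt{8/3}$. On it, the hyperbolic area element is at most $3\sqrt3$ times the Euclidean one, and the hyperbolic Dirichlet integral is at least $1/\sqrt3$ times the Euclidean one. The Payne--Weinberger bound $\pi^2/\mathrm{diam}^2$ for convex domains~\cite{PW} then shows that the first positive Neumann eigenvalue is at least $\pi^2/24>\frac14$.
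\end{proof}

By Claim~\ref{gap}, the equation $\Delta v+\frac14v=0$ has a positive solution on $\Sigma'$ with $v=1$ on $\partial\Sigma'$. On a thin collar $\{r\leq r_1\}$, let $\psi(r)$ solve $\psi''+\tanh(r)\psi'+\frac14\psi=0$ with $\psi(0)=0$ and $\psi'(0)=1$. Then $\psi$ is odd in $r$ and solves the same equation as $v$.

Let $m(x,y)$ be a regularized minimum on $(0,\infty)^2$: a smooth, positive, concave function, homogeneous of degree one, that equals $\min\{x,y\}$ when $x/y\notin(\frac12,2)$. For small $\delta>0$, define $u=m(\psi,\delta v)$ in the collar and $u=\delta v$ outside it. Then $u$ is smooth, positive in the interior, and equal to $\psi$ near $\partial\Sigma'$. By concavity and homogeneity of $m$, we have $\Delta u\leq-\frac14u$.

Let $X$ be obtained from $\Sigma'\times(\R/2\pi\mathbb Z)$ by collapsing the circles over $\partial\Sigma'$ to points. Give it the warped metric $ds^2+u^2d\theta^2$, a construction that goes back to~\cite{FS}. This is a smooth metric on a closed manifold, because $\psi$ is odd and $\psi'(0)=1$. Its scalar curvature is
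\[
\rho=-2-2\Delta u/u\geq-\tfrac32 .
\]
The fixed set of the isometry $\theta\mapsto-\theta$ is a separating, totally geodesic copy of $\Sigma$.

Next we lower $\rho$ to the constant $\rho_0=-\frac32-2\ve$ along $\Sigma$, by a local deformation of a standard kind (compare~\cite{BH}). Fix an even function $\zeta\in C_0^\infty(\R)$ with $\zeta(0)=0$ and $\zeta''\leq1=\zeta''(0)$. In Fermi coordinates $(x,t)$ about $\Sigma$, and for small $\tau>0$, put
\[
w(x,t)=\tfrac14\big(\rho(x,0)-\rho_0\big)\,\tau^2\zeta(t/\tau).
\]
Multiplying the metric by $e^{2w}$ changes the scalar curvature to
\[
e^{-2w}(\rho-4\Delta w-2|\nabla w|^2).
\]
This equals $\rho_0$ on $\Sigma$, and it is at least $\rho_0-O(\tau)$ everywhere. For small $\tau$, the new metric therefore has $\rho\geq-\frac32-3\ve$. Since $w$ and $\nabla w$ vanish on $\Sigma$, this surface is still hyperbolic and totally geodesic. By~\eqref{gauss}, its Jacobi operator is $\Delta+\frac14-\ve$, and $\rho-\Ric(N)=-\frac74-\ve$ along it.

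Magee, Puder and van Handel~\cite{MPvH} proved the following (see~\cite[Theorem~A.1]{LM} for an earlier version): with probability tending to $1$ as $d\to\infty$, a uniformly random cover of degree $d$ of a closed orientable hyperbolic surface has no eigenvalues below $\frac14-\ve$ other than those of the base, counted with multiplicity. By Claim~\ref{gap}, for all large $d$ the surface $\Sigma$ has a connected cover $M$ of genus $d+1$ with $\lambda_1(M)\geq\frac14-\ve$. The immersion $M\to\Sigma\subset X$ has index one and area $4\pi h(M)$.

For these surfaces, $\kappa\Area(M)=(3+6\ve)\pi h(M)$ in item~\ref{i1}, and $\kappa\Area(M)=(7+4\ve)\pi h(M)$ in item~\ref{i2}. This completes the proof of Theorem~\ref{main}.

\begin{remark}
Linear growth in $I$ is necessary in item~\ref{i3}. In the product of the unit sphere with a circle of length $2\pi j$, where $c=1$, the product of an equator with the circle has area $4\pi^2j$ and index $2j-1$. The constant $2(4+\sqrt{13})\pi\approx15.2\pi$ cannot be lowered below $12\pi$, as the equator of $\mathbb S^3$ shows.
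\end{remark}

\begin{remark}\label{onesided}
Two-sidedness cannot be dropped from Theorem~\ref{main}. In the round lens space $L(2j,1)$, minimizing area in the non-zero mod $2$ homology class produces a stable, embedded, one-sided minimal surface. By~\cite{BW} it has at least $j$ cross-caps, so items~\ref{i1} and~\ref{i2} fail for large $j$. The one-sided surface $\R P^1\times\R\subset\R P^2\times\R$ is stable and non-compact although $\rho=2$, so item~\ref{i3} fails too. This last example shows that item~3 of~\cite[Theorem~1.1]{MP} should also be read as a statement about two-sided surfaces.
\end{remark}

\section{The proof of Theorem~\ref{main2}}

After multiplying lengths by $\lambda$, we may assume that $\Inj(X)\geq1$, $|\sec_X|\leq1$ and $H\leq1$. We use three facts from~\cite[Theorems~1.1, 2.2 and~3.6]{MP}, which hold for one-sided and two-sided surfaces alike:
\begin{itemize}
\item $\Area(M)>0.325$.
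\item If $M$ is not compact, then its area is infinite. So we may assume that $M$ is closed.
\item There is a universal constant $C_s$ such that $|A_M|(x)\leq C_s/r$ whenever $r\leq1$ and the intrinsic ball $B_M(x,r)$ is stable.
\end{itemize}

\subsection{The two-sided case}

Item~\ref{i2} of Theorem~\ref{main} with $\kappa=4$ gives $h(M)\leq\frac{11}3I+\frac5{6\pi}\Area(M)$. This inequality also holds for $I=0$, by~\eqref{gauss} and $Q_V(1)\geq0$. Hence
\[
g(M)+1\leq2+\frac{22}{3}I+\frac5{3\pi}\Area(M).
\]
Since $\Area(M)>0.325$, the right-hand side is at most $23(I+1)\Area(M)$. If $g(M)\geq16I+4$, then $2+\frac{22}3I\leq\frac{11}{24}(g(M)+1)$. As $\frac5{3\pi}<\frac{13}{24}$, we conclude in this case that $\Area(M)\geq g(M)+1$.

\subsection{The one-sided case}

Now $M$ is minimal. We let $C$ denote universal constants, and we prove that
\begin{equation}\label{total}
\int_M|A_M|^2\leq C(I+1)\Area(M).
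\end{equation}
Since $K\geq-1-\frac12|A_M|^2$ and $\Area(M)>0.325$, item~1 of Theorem~\ref{main2} then follows from the Gauss--Bonnet formula. For embedded surfaces, an estimate of this form is due to Song~\cite{So}, who also combined unstable balls with monotonicity.

\begin{claim}\label{points}
There is a set $\mathcal P\subset X$ of at most $I$ points such that $|A_M|\leq4C_s/\delta$ on $M$, where $\delta=\min\{\frac14,d_X(\cdot,\mathcal P)\}$.
\end{claim}

\begin{proof}
On the compact set $\mathcal E=\{|A_M|\geq2C_s\}$ define $\varrho=2C_s/|A_M|\leq1$. Each ball $B_M(x,\varrho(x))$ with $x\in\mathcal E$ is unstable. Choose $x_1,x_2,\dots$ successively, with $x_j$ minimizing $\varrho$ among the points $x\in\mathcal E$ that satisfy $d_M(x,x_i)\geq\varrho(x)+\varrho(x_i)$ for all $i<j$. The corresponding balls are disjoint, so the process stops after at most $I$ steps.

Given $x\in\mathcal E$, let $i$ be the first index with $d_M(x,x_i)<\varrho(x)+\varrho(x_i)$. Then $\varrho(x_i)\leq\varrho(x)$, and so $d_M(x,x_i)\,|A_M|(x)\leq4C_s$. We take $\mathcal P$ to be the image of $\{x_i\}$ in $X$.
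\end{proof}

Fix $p\in\mathcal P$ and let $r=d_X(\cdot,p)$. On $\{r<1\}$, the vector field $Z=\ov\nabla(r^2/2)$ satisfies $\ov\nabla Z=\Id+O(r^2)$ by Hessian comparison. Along $M$, write $Z=Z^T+uN$ for a local unit normal $N$, and regard $A_M$ as the shape operator $-\ov\nabla N$. Minimality gives
\[
\Div_M(r^{-2}Z^T)=2u^2r^{-4}+O(1).
\]
Integrate this against a cutoff function of $r$ that equals $1$ for $r\leq\frac12$ and vanishes for $r\geq\frac34$. The points of $M$ that map to $p$ contribute with the favorable sign, and we obtain the monotonicity estimate
\begin{equation}\label{mono}
\int_{\{r\leq1/2\}}\frac{u^2}{r^4}\leq C\Area(M).
\end{equation}

The tangent field $Y=uA_MZ^T$ does not depend on the choice of $N$. We have
\[
\nabla u=-A_MZ^T+O(r^2),\qquad\nabla Z^T=\Id+uA_M+O(r^2).
\]
Since $A_M$ is traceless, $|A_MZ^T|^2=\frac12|A_M|^2(r^2-u^2)$, and the Codazzi equation gives $|\Div A_M|\leq C$. Therefore
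\[
\Div_MY=-\tfrac12r^2|A_M|^2+\tfrac32u^2|A_M|^2+O(r^2+r^3|A_M|).
\]
Let $\eta=\max\{2-r/\delta,0\}\leq1$. On the support of $\eta$ we have $r\leq\frac12$ and $|\nabla\eta|\leq6/r$, and also $|A_M|\leq8C_s/r$ by Claim~\ref{points}. Apply the divergence theorem to the bounded field $\eta^2r^{-2}Y$. This gives
\[
\frac12\int_M\eta^2|A_M|^2\leq C\int_{\{r\leq1/2\}}\Big(\frac{u^2}{r^4}+1\Big)+C\int_M\eta\,|A_M|\frac{|u|}{r^2}.
\]
By Cauchy--Schwarz and~\eqref{mono}, $\int\eta^2|A_M|^2\leq C\Area(M)$.

Every point with $\delta<\frac14$ has $\eta=1$ for some $p\in\mathcal P$, and $|A_M|\leq16C_s$ at all other points. Summing over $\mathcal P$ proves~\eqref{total}.

\subsection{Optimality of the dependence on $I$}

For $g\geq2$, the Lawson surface $\xi_{g,1}$ in the unit sphere $\mathbb S^3$ has genus $g$, area less than $8\pi$~\cite{Ku} and index $2g+3$~\cite{KW}. Here $\lambda=1$. Thus any admissible constant in item~1 of~\cite[Theorem~1.1]{MP} satisfies $C_1(2g+3)<8\pi/(g+1)$. Likewise, whichever universal constant is used in item~2 of that theorem, the threshold must satisfy $G(2g+3)>g$ for large $g$. This finishes the proof of Theorem~\ref{main2}.

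\end{document}
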